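\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\PCP}{\mathsf{PCP}}
\newcommand{\PCPP}{\mathsf{PCPP}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}\,}
\newcommand{\idx}{\mathrm{idx}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}

\begin{document}

\title{Short PCPPs with (very) fast verification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every language in nondeterministic time $t$ has a constant-query $\PCP$ of proximity of length $O(t\log t)$, whose verifier runs in time $\polylog t$. Up to a constant factor, this is the size of the classical Cook--Levin formula for the same computation, which has no soundness gap at all. Earlier systems with such a fast verifier had length $t\cdot\polylog t$. The recent $\PCP$ of Gay and Jeronimo gives length $O(t\log^2t)$ with a verifier running in time $\poly(t)$, and leaves both fast verification and proximity open.

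For bounded tiling problems we obtain, with the same verification cost, proofs whose length is linear in the area. Both results rest on an elementary construction of multiplicative locally testable codes, in which the checks, and all the codewords that the verifier needs, are computable in polylogarithmic time.
\end{abstract}

\section{Introduction}

A probabilistically checkable proof ($\PCP$) encodes a witness so that it can be verified by inspecting a constant number of its bits. In a \emph{$\PCP$ of proximity} ($\PCPP$) \cite{BGHSV06,DR06} the input is an oracle as well, and only inputs that are far from the language must be rejected. Two costs remain once the number of queries is fixed: the length of the proof and the running time of the verifier. Since the work of Babai, Fortnow, Levin and Szegedy \cite{BFLS91}, the aim has been to make both small at once. A verifier that needs longer than the computation itself to decide where to look cannot be used to delegate that computation.

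Ben-Eliezer, Fischer, Levi and Rothblum \cite{BFLR20} single out the existence of constant-overhead $\PCPP$s as a central problem, and they come close to it for particular hard-to-test properties. For general computations the overhead remained polylogarithmic \cite{BS08,Din07,Mie09} until Gay and Jeronimo \cite{GJ26a} obtained $\PCP$s of length $O(n\log n)$ for circuits of size $n$.

For a machine running in time $t$, their theorem gives length $O(t\log^2t)$. One logarithm is spent on turning the machine into a circuit, and another on routing the wires. Their verifier computes a routing schedule and several long codewords, which takes time $\poly(t)$. They leave open whether polylogarithmic time is possible, and they do not treat proximity. For comparison, the classical formula describing the same computation has $O(t\log t)$ clauses \cite{PF79,Coo88}. We therefore ask:

\begin{quote}
\emph{Can a time-$t$ computation be checked in time $\polylog t$, with a constant number of queries, from a proof that is no longer than its Cook--Levin formula?}
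\end{quote}

\subsection{Our Results}

The answer is positive, up to a constant factor. Call a $\PCPP$ of length $N$ \emph{fast} if its verifier makes $O(1)$ queries, tosses $\log N+O(1)$ coins, runs in time $\polylog N$, and rejects with probability proportional to the distance of the input from the property (see Definition~\ref{def:fast}).

\begin{theorem}\label{thm:TM}
Let $M$ be a nondeterministic multi-tape Turing machine that halts within $t\ge n$ steps on inputs of length $n$. The set of strings in $\zo^n$ accepted by $M$ has a fast $\PCPP$ of length $O(t\log t)$.
\end{theorem}

The verifier receives only $n$ and $t$, in binary, and uses no preprocessing. When the input is given explicitly we get an ordinary $\PCP$ of length $O(t\log t)$, verified in time $\poly(n,\log t)$ (Corollary~\ref{cor:PCP}).

\paragraph{Random access machines.}
Theorem~\ref{thm:TM} is a special case of the following statement.

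\begin{theorem}[informal restatement of Theorem~\ref{thm:word}]\label{thm:wordintro}
A nondeterministic computation with $m$ steps on $O(m)$ words of length $w=\Theta(\log m)$ has a fast $\PCPP$ of length $O(mw^2)$. A single step may be any operation that can be checked on an $O(w)\times O(w)$ grid.
\end{theorem}

\paragraph{Linear length.}
For computations that use the whole grid in each step, the overhead is constant. Fix a finite set of Wang tiles, that is, unit squares with colored sides, whose colors include $0$ and $1$.

\begin{theorem}\label{thm:tiling}
Let $n\le s$ and $s,s'\ge\log(ss')$. Consider the set of $x\in\zo^n$ for which the rectangle of width $s$ and height $s'$ has a tiling whose top boundary is $x0^{s-n}$ and whose remaining boundary is colored $0$. This set has a fast $\PCPP$ of length $O(ss')$.
\end{theorem}

We do not obtain linear length for Turing machines, and we do not improve the bound of \cite{GJ26a} for arbitrary circuits. Both problems remain open. Our constants are very large.

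\subsection{Techniques}

We follow the framework of \cite{GJ26a}. The data is an array indexed by a finite group $\Gamma$. It is encoded by a locally testable code that is systematic, invariant under $\Gamma$, and closed under multiplication up to a change of degree. With such a code, local equations that are required to hold at \emph{every} element of $\Gamma$ can be verified with constant overhead. The equations may involve public arrays, but the verifier must then evaluate their encodings. In \cite{GJ26a} the public arrays include the routing schedule, and the encoder is constructed in time polynomial in $|\Gamma|$.

We arrange for the verifier never to evaluate the encoder of a large group. Take $\Gamma=G\times H\times H$, where $G$ is a large matrix group and $|H|=\Theta(\log t)$. We view each $g\in G$ as a processor that owns a small square grid $H\times H$. Only two kinds of public data are used:
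\begin{itemize}
\item Arrays that depend only on the position in the grid. Their encodings are pulled back from the code of the small group $H\times H$, where linear algebra takes time $\polylog t$.
\item The entries of the matrix $g$. In our codes these are codewords \emph{as they stand}.
\end{itemize}
Thus every processor knows its own name, and all processors follow the same rules. Everything else, including the routing, is chosen by the prover. Each processor simulates $\log t$ steps of the machine, and exchanges a constant number of records of length $O(\log t)$ over $O(\log t)$ rounds. The simulation and the routing each fit in the grid. The two logarithms of \cite{GJ26a} are therefore added rather than multiplied.

This plan needs codes with explicit checks, with low-degree matrix entries, and with compatible codes on quotient groups. We construct them in Sections~\ref{sec:codes} and~\ref{sec:test}. They are Reed--Solomon codes on the rows and columns of $|\Gamma|$ copies of a grid of constant size, where the copies are glued along a polynomial matrix. The local codes have very low rate, so counting constraints does not show that there are many codewords. Instead, we extend codewords to power series by an infinite product of Frobenius twists, and then lower their degree by repeatedly extracting square roots. The same power series prove that the underlying graph expands.

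\subsection{Related work}

\paragraph{Short $\PCP$s.}
Fast verification with quasilinear length was achieved in \cite{BGHSV05}, with a constant number of queries in \cite{Mie09}, and with a quasilinear-time prover in \cite{BCGT13}. We make no claim about the running time of the prover. Linear length with $n^\varepsilon$ queries appears in \cite{BKKMS16}.

The closest work is \cite{GJ26a}. The use of equivariant systematic codes, the test for vanishing by means of the opposite code, and the treatment of routing time as another group coordinate all appear there. Lemma~\ref{lem:system} is a version of their certificate.

\paragraph{Codes.}
The existence of good multiplicative locally testable codes is not new, see \cite{GJ26a,Cos26}. We give a separate construction for the sake of the features listed above. Matrix entries were used as codewords by Dinur, Liu and Zhang \cite{DLZ23}, and Frobenius twists of local codes appear in \cite{GJ26b}. Our square root map is the Cartier operator familiar from Christol's theorem \cite{CKMR80}. The analysis of the tester adapts that of \cite{DELLM22} (see also \cite{PK22}).

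\paragraph{Simulating machines.}
We use the block simulation of Hopcroft, Paul and Valiant \cite{HPV75}, the memory check of Blum et al.\ \cite{BEGKN94}, and Valiant's two-phase routing \cite{Val82}. Robson \cite{Rob91} gave a reduction of size $O(t\log t)$, without a gap, for random access machines.

\section{Preliminaries}

We write $\dist$ for relative Hamming distance, with $\dist(x,\emptyset)=1$. Hidden constants may depend on the machine or on the set of tiles, and all running times and areas are assumed to exceed a suitable constant. Throughout,
\[
r=2^{40},\quad q=r^2,\quad \F=\mathrm{GF}(q),\quad D=225,\quad c=2Dr,\quad \Delta=c+2,\quad d=4c.
\]
Note that $\Delta/q<10^{-9}$.

\subsection{Probabilistically checkable proofs of proximity}

\begin{definition}[Fast $\PCPP$]\label{def:fast}
Consider a family of properties $\calP\subseteq\zo^n$ indexed by a constant number of integer parameters. It has a \emph{fast $\PCPP$ of length $N$} if there is a verifier that, given the parameters in binary, tosses $\log N+O(1)$ coins, runs in time $\polylog N$, makes $O(1)$ non-adaptive queries to $x\in\zo^n$ and $\pi\in\zo^N$, and satisfies the following.
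\begin{enumerate}
\item (Completeness) If $x\in\calP$, then some $\pi$ is accepted with probability $1$.
\item (Soundness) For all $x$ and $\pi$, the rejection probability is $\Omega(\dist(x,\calP))$.
\end{enumerate}
\end{definition}

Repeating the verifier $O(1/\varepsilon)$ times rejects $\varepsilon$-far inputs with probability $2/3$. We describe verifiers that sample uniformly from a set of size $N'$. With $\lceil\log N'\rceil$ coins one can give each element at least half of its uniform probability, which changes only the constant in the soundness condition.

\subsection{Bivariate testing and packet routing}

We use two published results.

\begin{lemma}[Polishchuk and Spielman \cite{PS94}]\label{lem:PS}
Let $e\le q/10$, and let $A,B:\F^2\to\F$, where $A$ has degree at most $e$ in the first variable and $B$ has degree at most $e$ in the second. If $A$ and $B$ differ at $\mu<q^2/100$ points, then there is a polynomial $Q$, of degree at most $e$ in each variable, such that $A=B=Q$ at all but at most $2\mu$ points.
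\end{lemma}

\begin{lemma}[Leighton, Maggs and Rao \cite{LMR94}]\label{lem:LMR}
Suppose that packets are assigned simple paths of length at most $L$ in a graph, and that each edge lies on at most $L$ of the paths. Then there is a schedule of length $O(L)$ that delivers all packets, in which each edge carries at most one packet per step and the queue of each edge always holds $O(1)$ packets. (Packets that have not yet left, or have already arrived, wait at their endpoints.)
\end{lemma}

\subsection{A family of groups}

For $\ell\ge1$ let $R_\ell=\F[z]/(z^\ell)$ and $G_\ell=\mathrm{SL}_3(R_\ell)$. The \emph{digits} of $g\in G_\ell$ are the $9\ell$ coefficients of its entries. Write $e_{ij}(y)=I+yE_{ij}$ for $i\ne j$, and put $\theta=1+z$. Let $S_\ell$ be the list of all $e_{ij}(\beta)$ with $\beta\in\F$, together with the six diagonal matrices whose diagonal is a permutation of $(\theta,1,\theta^{-1})$. This list contains $I$, is closed under inverses, and has constant length. The \emph{Cayley graph} of $G_\ell$ joins $g$ to $sg$ for $s\in S_\ell$.

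\begin{lemma}\label{lem:group}
The following hold for every $\ell\ge1$.
\begin{enumerate}
\item $G_\ell$ is generated by the matrices $I+\beta N$, where $\beta\in\F$ and $N$ is one of $E_{12},E_{21},E_{23},E_{32},zE_{12}$.
\item The Cayley graph has diameter $O(\ell)$.
\item $|G_\ell|=|G_1|\cdot q^{8(\ell-1)}$. There is a bijection $\idx:G_\ell\to\{0,\dots,|G_\ell|-1\}$ that is computed from the digits by an explicit circuit of size $O(\ell)$, and is inverted in time $\poly(\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $R_\ell$ is local, so Gaussian elimination writes every element of $G_\ell$ as a product of $O(1)$ matrices $e_{ij}(y)$.

For the first item, the first four families generate $\mathrm{SL}_3(\F)$, which in characteristic $2$ contains the permutation matrices. Conjugation gives all $e_{ij}(\beta z)$. The relation $[e_{ij}(y),e_{jk}(z)]=e_{ik}(yz)$, for distinct $i,j,k$, then gives all $e_{ij}(y)$.

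For the second, conjugation by a suitable diagonal member of $S_\ell$ maps $e_{ij}(y)$ to $e_{ij}(\theta y)$. Every $y$ is a polynomial in $\theta$ of degree below $\ell$, so Horner's rule writes $e_{ij}(y)$ as a word of length at most $3\ell$.

For the third, fix $g\bmod z$ and take the first entry whose cofactor is nonzero modulo $z$. The $8(\ell-1)$ remaining digits of the other eight entries are arbitrary, and they determine this entry through $\det g=1$. Let $\idx(g)$ be the rank of $g\bmod z$ in a fixed ordering of $G_1$, followed by these digits in binary.
\end{proof}

\begin{lemma}\label{lem:route}
Suppose that every vertex of the Cayley graph of $G_\ell$ is the source of four packets and the destination of four packets. The packets can be delivered in $O(\ell)$ steps, so that in each step every packet stays put or crosses one edge, and every vertex always holds $O(1)$ packets.
\end{lemma}

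\begin{proof}
Fix a shortest word for each group element. For a packet from $g$ to $g'$, choose $y\in G_\ell$ uniformly and independently. Go from $g$ to $y$ along the word for $yg^{-1}$, and then from $y$ to $g'$ along the word for $g'y^{-1}$.

The first word has the same distribution for every $g$. Summing over all sources, the expected number of packets that reach a given vertex after exactly $j$ letters is therefore at most four. The same holds for the second word, counting backwards from the destinations. So each vertex lies on $O(\ell)$ paths in expectation. By Chernoff's inequality and a union bound over the $2^{O(\ell)}$ vertices, there is a choice for which every vertex lies on $O(\ell)$ paths. Remove cycles and apply Lemma~\ref{lem:LMR}.
\end{proof}

\section{Codes with explicit checks}\label{sec:codes}

\subsection{The construction}

Let $\calA$ be a finite-dimensional associative $\F$-algebra with a unit, and let $N_1,\dots,N_{15}\in\calA$ satisfy $N_i^2=0$. Let $\Gamma$ be the group generated by all $1+\beta N_i$ with $\beta\in\F$. Fix distinct nonzero $\alpha_1,\dots,\alpha_{15}\in\F$, and polynomials $\lambda_i$ of degree at most $15$ with $\lambda_i(0)=0$, $\lambda_i(\alpha_i)=1$ and $\lambda_i(\alpha_j)=0$ for $j\ne i$. Define
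\[
\gamma(a,b)=\prod_{i=1}^{15}\bigl(1+b\,\lambda_i(a)N_i\bigr)\in\calA[a,b],
\qquad
\tau(\alpha,\beta)=\gamma(\alpha,\beta^r)\in\Gamma\quad(\alpha,\beta\in\F).
\]
Each factor is its own inverse. Hence $\gamma$ and $\gamma^{-1}$ are polynomials of degree at most $D$ in each variable.

\begin{definition}[The code $C_e$]
A \emph{point} is a pair $(p,g)\in\F^2\times\Gamma$. For $\alpha,\beta\in\F$ and $g\in\Gamma$, the \emph{column} $(\alpha,g)$ and the \emph{row} $(\beta,g)$ are, respectively,
\[
\bigl\{((\alpha,y),\,g):y\in\F\bigr\}
\qquad\text{and}\qquad
\bigl\{((y,\beta),\,g\,\tau(y,\beta)):y\in\F\bigr\}.
\]
Rows and columns are called \emph{lines}, and $g$ is their \emph{label}. The code $C_e=C_e(\Gamma)$ consists of the functions $f:\F^2\times\Gamma\to\F$ whose restriction to every line has degree at most $e$ in $y$.
\end{definition}

Let $o=(0,0)$. We call $f(o,\cdot):\Gamma\to\F$ the \emph{message} of $f$.

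Every point lies on one row and one column. Let $\calG$ be the $q$-regular bipartite graph whose vertices are the lines and whose edges are the points. This graph is connected. Indeed, $\tau(\alpha,0)=\tau(0,\beta)=1$, so the row $(0,g)$ meets every column labelled $g$, and the column $(0,g)$ meets every row labelled $g$. Moreover, the row $(\beta,g)$ meets a column labelled $g(1+\beta^rN_i)$, and these factors generate $\Gamma$.

\begin{observation}\label{obs:code}
The following are immediate from the definition.
\begin{enumerate}
\item The pointwise product of words of $C_e$ and $C_{e'}$ lies in $C_{e+e'}$.
\item If $f\in C_e$ and $s\in\Gamma$, then the \emph{translate} $(p,g)\mapsto f(p,sg)$ lies in $C_e$.
\item For every linear map $\psi:\calA\to\F$, the function $(p,g)\mapsto\psi(g)$ lies in $C_D$.
\item Let $\phi$ be a homomorphism of $\F$-algebras defined on $\calA$, and construct the code of $\phi(\Gamma)$ from the elements $\phi(N_i)$. If $f\in C_e(\phi(\Gamma))$, then $(p,g)\mapsto f(p,\phi(g))$ lies in $C_e(\Gamma)$.
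\end{enumerate}
\end{observation}

\subsection{Interpolation}

We show that every function on $\Gamma$ is the message of a word of $C_c$. The proof works with power series.

For $\beta\in\F$, a \emph{row series} is an expression $\sum_{j\ge0}P_j(a)(b-\beta)^j$ with $P_j\in\F[a]$. It has \emph{weight at most $e$} if $\deg P_j\le e+cj$ for all $j$. A \emph{column series} $\sum_jP_j(b)(a-\alpha)^j$ and its weight are defined symmetrically. Weights add under multiplication. For $p=(\alpha,\beta)$, both kinds of series can be expanded in the ring $O_p=\F[[a-\alpha,b-\beta]]$, and expansion is an injective ring homomorphism.

\begin{definition}[Formal words]
A \emph{formal word of weight at most $e$} assigns a series $f_{p,g}\in O_p$ to every point, subject to the following condition. On each row $(\beta,g)$, the $q$ assigned series are the expansions of a single row series in powers of $b-\beta$, of weight at most $e$. The symmetric condition holds on each column. We denote the space of these words by $J_e$.
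\end{definition}

We have $J_eJ_{e'}\subseteq J_{e+e'}$, and $J_e$ is closed under translation. Multiplication by $a^ib^j$ maps $J_e$ into $J_{e+\max(i,j)}$. The constant terms of a word of $J_e$ form a word of $C_e$.

\begin{lemma}\label{lem:interp}
There is $\tilde u\in J_c$ such that the constant term of $\tilde u_{o,g}$ is $1$ for $g=1$, and is $0$ for every other $g$.
\end{lemma}

\begin{proof}
We first find such a word of some finite weight, and then reduce the weight.

\emph{Step 1: finite weight.} For $i\ge0$ and $Q=q^i$, put
\[
\gamma_i=\gamma(a^Q,b^{rQ}),\qquad \gamma_i'=\gamma(a^{qQ},b^{rQ}),\qquad
A_i=(\gamma_i')^{-1}\gamma_i,\qquad B_i=\gamma_{i+1}(\gamma_i')^{-1}.
\]
These are polynomials with coefficients in $\calA$, and we measure their weight coordinatewise.

The polynomial $A_i-1$ is divisible by $a^{qQ}-a^Q=(a^q-a)^Q$, and its degree in $b$ is at most $2DrQ=cQ$. So for every $\alpha\in\F$, the polynomial $A_i$ is a column series of weight at most $0$ that equals $1$ modulo $(a-\alpha)^Q$. Likewise, $B_i-1$ is divisible by $(b^q-b)^{rQ}$, and its degree in $a$ is at most $2DqQ=c\cdot rQ$. So for every $\beta\in\F$, the polynomial $B_i$ is a row series of weight at most $0$ that equals $1$ modulo $(b-\beta)^{rQ}$. Therefore the limits
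\[
Y_\alpha=\lim_{i\to\infty}A_{i-1}\cdots A_0,
\qquad
X_\beta=\lim_{i\to\infty}B_{i-1}\cdots B_0\,\gamma_0
\]
exist as a column series and a row series respectively, each of weight at most $D$.

Since $B_i\gamma_i=\gamma_{i+1}A_i$, we have $B_{i-1}\cdots B_0\gamma_0=\gamma_iA_{i-1}\cdots A_0$. At $p=(\alpha,\beta)$ we have $a^Q=\alpha+(a-\alpha)^Q$ and $b^{rQ}=\beta^r+(b-\beta)^{rQ}$, so $\gamma_i$ converges to the constant $\tau(p)$. Passing to the limit,
\[
X_\beta=\tau(\alpha,\beta)\,Y_\alpha\qquad\text{in }\calA\otimes O_p .
\]
Assign $gY_\alpha$ to the point $((\alpha,\beta),g)$. On the column $(\alpha,g)$ this is the single series $gY_\alpha$. On the row $(\beta,g)$ it is the single series $gX_\beta$. Hence each $\F$-coordinate of this assignment lies in $J_D$. Since $Y_0\equiv1$ modulo $a$, the constant term at $(o,g)$ is $g$. The indicator of the identity is a polynomial in the $\F$-coordinates of $g$. Substituting the formal words into this polynomial gives a word in some $J_e$ with the required constant terms.

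\emph{Step 2: reducing the weight.} Every $f\in O_p$ has a unique expression
\[
f=f_0^2+af_1^2+bf_2^2+abf_3^2\qquad(f_i\in O_p).
\]
This holds because $\F$ is perfect of characteristic $2$, and $1,a,b,ab$ is a basis of $O_p$ over its subring of squares. Put $\Lambda f=f_0$.

A row series $f=\sum c_{ij}a^i(b-\beta)^j$ has an expression of the same form in row series. Writing $(b-\beta)^{2j+1}=(b-\beta)^{2j}(b+\beta)$ shows that in it
\[
f_0=\sum_{i,j}\sqrt{c_{2i,2j}+\beta c_{2i,2j+1}}\;a^i(b-\beta)^j .
\]
By uniqueness, this one series expands to $\Lambda f$ at every point of the row. If $f$ has weight at most $e$, then a nonzero coefficient of $f_0$ satisfies $2i\le e+c(2j+1)$. So $f_0$ has weight at most $\lfloor(e+c)/2\rfloor$. The same holds for columns, and thus $\Lambda$ maps $J_e$ into $J_{\lfloor(e+c)/2\rfloor}$.

At $p=o$, the constant term of $f$ is the square of that of $\Lambda f$, so constant terms in $\zo$ are preserved there. Applying $\Lambda$ sufficiently many times to the word of Step~1 gives $\tilde u$.
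\end{proof}

Let $u\in C_c$ consist of the constant terms of $\tilde u$. For every $x:\Gamma\to\F$, the word
\begin{equation}\label{eq:enc}
\mathrm{Enc}(x)(p,g)=\sum_{h\in\Gamma}x(h)\,u(p,h^{-1}g)
\end{equation}
lies in $C_c$ and has message $x$.

\subsection{Expansion and distance}

\begin{lemma}\label{lem:degenerate}
If $E$ is a nonempty set of at most $|\Gamma|$ points, then some line contains at least one and at most $\Delta$ points of $E$.
\end{lemma}

\begin{proof}
Suppose that every line meeting $E$ contains at least $c+3$ of its points. Fix an integer $K>2c$. Multiply the $|\Gamma|$ translates of $\tilde u$ by the monomials $a^ib^j$ with $0\le i,j\le K$. This gives $|\Gamma|(K+1)^2$ words of $J_{c+K}$. They are linearly independent, because the matrix of the translates at the points $(o,g)$ is a permutation matrix modulo $(a,b)$, and so is invertible over $O_o$.

Vanishing to order $K$ at all points of $E$ imposes at most $|\Gamma|K(K+1)/2$ linear conditions. Hence some nonzero $f\in J_{c+K}$ vanishes in this way. As $\calG$ is connected and expansion is injective, the series of $f$ on every line is nonzero.

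The \emph{order} of a line is the least $j$ for which the coefficient $P_j$ of its series is nonzero. Among the lines that meet $E$, take one of the least order $\mu$. By symmetry we may assume that it is a row. Consider a point of $E$ on it, with first coordinate $\alpha$. The column through this point has order at least $\mu$, so $P_\mu$ vanishes at $\alpha$ with multiplicity at least $\mu$. Since $f$ vanishes to order $K$ at the point, the multiplicity is also at least $K-\mu$. With $\kappa=\max(\mu,K-\mu)\ge K/2$ we obtain
\[
(c+3)\kappa\le\deg P_\mu\le c+K+c\mu\le c+(c+2)\kappa .
\]
Thus $\kappa\le c$, contradicting $K>2c$.
\end{proof}

\begin{corollary}\label{cor:exp}
Every set $V$ of at most $|\Gamma|/q$ vertices of $\calG$ spans at most $\Delta|V|$ edges. Every nonzero word of $C_{2d}$ has relative weight greater than $q^{-2}$.
\end{corollary}

\begin{proof}
The set $V$ spans at most $|\Gamma|$ edges. By Lemma~\ref{lem:degenerate}, they can all be removed by repeatedly deleting a vertex with at most $\Delta$ remaining edges. For the second claim, a line that meets the support of a word of $C_{2d}$ meets it in at least $q-2d>\Delta$ points. So the support has more than $|\Gamma|$ points.
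\end{proof}

\section{Local testing}\label{sec:test}

We now extend $C_d$ to a locally testable code, by imposing the same constraints on the other side of the group.

\begin{definition}[The code $L$]
The code $L$ consists of the functions $U:\F^2\times\Gamma\times\F^2\to\F$ such that
\begin{enumerate}
\item $(p,g)\mapsto U(p',g,p)$ lies in $C_d$ for every $p'$, and
\item $(p',g)\mapsto U(p',g^{-1},p)$ lies in $C_d$ for every $p$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:extend}
For every $f\in C_d$ there is $U\in L$ with $U(o,g,p)=f(p,g)$ for all $p$ and $g$. If the message of $f$ is zero, then in addition $U(p',g,o)=0$ for all $p'$ and $g$.
\end{lemma}

\begin{proof}
Put $U(p',g,p)=\sum_hu(p',h)f(p,hg)$. For fixed $p'$, this is a combination of translates of $f$. For fixed $p$, the function $U(p',g^{-1},p)=\sum_hf(p,h)u(p',hg)$ is a combination of translates of $u$. So $U\in L$. Substituting $p'=o$ and $p=o$ gives the two assertions.
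\end{proof}

The domain of $L$ has lines in four \emph{directions}. Directions 1 and 2 are the rows and columns in the first condition, and directions 3 and 4 are the rows and columns in the second. Each point lies on one line of each direction. A line is \emph{violated} by $U$ if the restriction of $U$ to it has degree greater than $d$.

\begin{lemma}\label{lem:LTC}
If $U$ violates a $\rho$ fraction of the lines, then $\dist(U,L)\le16q^5\rho$.
\end{lemma}

\begin{proof}
\emph{Planes.} A line of direction 1 or 2 has the form $y\mapsto(p',\,g\,\sigma(y),\,p(y))$, where $\sigma(y)=\tau(p(y))$ for a row and $\sigma(y)=1$ for a column. Similarly, a line of direction 3 or 4 has the form $y'\mapsto(p'(y'),\,\sigma'(y')^{-1}g,\,p)$. Combining the two gives a \emph{plane}
\[
(y,y')\mapsto\bigl(p'(y'),\ \sigma'(y')^{-1}g\,\sigma(y),\ p(y)\bigr).
\]
It is a $q\times q$ grid made of $2q$ lines, and has one of the types $13$, $14$, $23$, $24$. Each line lies in two planes. Each point lies in four planes, which the four lines through it join in a cycle.

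Two families of copies of $\calG$ will be used.
\begin{itemize}
\item[(a)] The lines of directions 1 and 2, with the points as edges, form disjoint copies of $\calG$, one for each $p'$. The same is true of directions 3 and 4.
\item[(b)] Fix the map $p'(\cdot)$ in the description of a line of direction 3 or 4. The resulting lines are indexed by the pairs $(p,g)$, and the planes containing them are indexed by the rows and columns of these pairs. So they form a copy of $\calG$, with planes as vertices and lines as edges. The same is true of directions 1 and 2, and each plane belongs to two such copies. By Corollary~\ref{cor:exp}, a set $V$ of at most $|\Gamma|/q$ planes contains both planes of at most $2\Delta|V|$ lines.
\end{itemize}

\emph{Local correction.} Let $\nu=4q^3|\Gamma|\rho$ be the number of violated lines. If $4q\nu>|\Gamma|/q$ then $16q^5\rho>1$, so assume otherwise. Assign to every plane $v$ a polynomial $Q_v$ of degree at most $d$ in each variable. Initially $Q_v=U|_v$ if $v$ has no violated line, and $Q_v=0$ for the at most $2\nu$ other planes. A line is \emph{disputed} if the polynomials of its two planes differ on it. Initially at most $4q\nu$ lines are disputed.

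As long as changing a single $Q_v$ reduces the number of disputed lines, make such a change. This stops after at most $4q\nu$ changes, with a set $Z$ of at most $|\Gamma|/q$ disputed lines. If $Z$ is empty, then the polynomials define a word of $L$. It differs from $U$ in at most $q^2(2\nu+4q\nu)$ points, that is, in at most a $24q^2\rho$ fraction of them. It remains to show that $Z$ is empty.

Let $\delta_v$ be the number of disputed lines in $v$. Call $v$ \emph{heavy} if $\delta_v\ge q/4$, and \emph{warm} if $\delta_v\ge q/3200$. There are at most $6400|Z|/q\le|\Gamma|/q$ warm planes.

\emph{Few disputed lines lie in heavy planes.} Let $v$ be heavy. Define a function $A$ on $v$ by taking, on each line of the first direction of $v$, the polynomial of the other plane through that line. Define $B$ in the same way for the second direction. Suppose that $A$ and $B$ differ at $\mu<q^2/100$ points. The polynomial $Q$ of Lemma~\ref{lem:PS} then differs from the neighboring planes on at most $4\mu/(q-d)\le5\mu/q$ lines. Since replacing $Q_v$ by $Q$ is no improvement, $q/4\le5\mu/q$, which is a contradiction. So $A$ and $B$ differ at $q^2/100$ points or more.

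At each such point, the two planes adjacent to $v$ in the cycle disagree. One of them therefore disagrees with the fourth plane. So one of these two neighbors of $v$ has a disputed line that crosses, at this point, the line it shares with $v$. A neighbor $v'$ accounts for at most $\min(\delta_{v'},q)$ points in this way. The neighbors that are not warm account for at most $2q\cdot q/3200$ points in total. Hence at least $q/1600$ lines of $v$ lead to warm planes.

Heavy planes are warm, so by (b) their number $h$ satisfies
\[
h\cdot\frac{q}{1600}\le2\cdot2\Delta\cdot\frac{6400|Z|}{q}.
\]
Thus at most $2qh\le10^8(\Delta/q)|Z|\le|Z|/10$ disputed lines lie in heavy planes.

\emph{Few disputed lines avoid heavy planes.} Take a disputed line, say of direction 1, neither of whose planes is heavy. The two planes disagree at $0.9q$ of its points or more. At each of these points, another line of the cycle is disputed. Lines of directions 3 and 4 account for fewer than $q/2$ of the points, since they lie in the two planes. So at $0.4q$ points or more, the line of direction 2 is disputed.

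By (a) and Corollary~\ref{cor:exp}, the disputed lines span at most $\Delta|Z|$ edges in the copies of $\calG$ from (a). Each edge is counted at most twice. So at most $2\Delta|Z|/(0.4q)\le|Z|/10$ disputed lines avoid heavy planes.

Altogether $|Z|\le|Z|/5$, and so $Z$ is empty.
\end{proof}

\section{$\PCPP$ construction}

\subsection{Systems over a group}

A \emph{system over $\Gamma$} consists of a constant number of unknown arrays $x_i:\Gamma\to\F$, a constant number of public arrays $\mu_i:\Gamma\to\F$, a list $S$ of a constant number of elements of $\Gamma$, and a predicate $\varphi$. The arrays $x_i$ are a \emph{solution} if
\[
\varphi\bigl((x_i(sg))_{i,\,s\in S},\ (\mu_i(g))_i\bigr)\quad\text{holds for every }g\in\Gamma .
\]

\begin{lemma}\label{lem:system}
Suppose that every $\mu_i$ is the message of a word $\tilde\mu_i\in C_{2c}$. There are a constant $\rho_0>0$ and a constant-query verifier, for proofs of length $O(|\Gamma|)$ that contain designated arrays $\hat x_i:\Gamma\to\F$, such that the following hold.
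\begin{enumerate}
\item Every solution is the designated part of a proof that is always accepted.
\item If a proof is rejected with probability $\rho<\rho_0$, then there is a solution $(x_i^*)$ with $\dist(\hat x_i,x_i^*)=O(\rho)$ for all $i$.
\end{enumerate}
The verifier samples one element of $\F^2\times\Gamma\times\F^2$. It then performs $O(1)$ operations in $\Gamma$ and $O(1)$ evaluations of $\tau$ and of the words $\tilde\mu_i$.
\end{lemma}

\begin{proof}
The predicate $\varphi$ is the zero set of a polynomial, which is computed by an arithmetic circuit of constant size. Add an unknown array for each gate. We may then assume that $\varphi$ is a conjunction of $O(1)$ equations $P_j=0$ of degree at most two.

The proof consists of functions $U_i$ and $V_j$ on $\F^2\times\Gamma\times\F^2$, one for each unknown array and one for each equation. The designated arrays are $\hat x_i=U_i(o,\cdot,o)$. The verifier is described in Figure~\ref{fig:verifier}.

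\begin{figure}[ht]
\centering
\fbox{\parbox{0.92\textwidth}{
\underline{\texttt{System-Verifier}}

\smallskip
Choose $(p',g,p)$ uniformly. Accept if and only if all of the following checks pass.
\begin{enumerate}
\item None of the four lines through $(p',g,p)$ is violated by any $U_i$ or $V_j$.
\item For every $j$: \ $V_j(o,g,p)=P_j\bigl((U_i(o,sg,p))_{i,s},\ (\tilde\mu_i(p,g))_i\bigr)$.
\item For every $j$: \ $V_j(p',g,o)=0$.
\end{enumerate}}}
\caption{The verifier for a system over $\Gamma$.}\label{fig:verifier}
\end{figure}

\emph{Completeness.} Given a solution, let $f_i=\mathrm{Enc}(x_i)\in C_c$ as in \eqref{eq:enc}. By Observation~\ref{obs:code}, the word
\[
(p,g)\mapsto P_j\bigl((f_i(p,sg))_{i,s},(\tilde\mu_i(p,g))_i\bigr)
\]
lies in $C_{4c}=C_d$, and its message is zero. Let $U_i$ and $V_j$ be the extensions of $f_i$ and of this word given by Lemma~\ref{lem:extend}. All three checks pass.

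\emph{Soundness.} By Lemma~\ref{lem:LTC}, the functions $U_i,V_j$ are $O(\rho)$-close to words $U_i^*,V_j^*\in L$. Each query in Checks 2 and 3 is uniform over a subset of density $q^{-2}$. So the corrected words fail these checks with probability $O(\rho)$, which is below $q^{-2}$ if $\rho_0$ is small enough.

For the corrected words, the difference of the two sides in Check 2 is a word of $C_{2d}$. The left side of Check 3 is a word of $C_d$ after replacing $g$ by $g^{-1}$. By Corollary~\ref{cor:exp}, both vanish identically. Setting $p=p'=o$ shows that the arrays $x_i^*=U_i^*(o,\cdot,o)$ satisfy every equation at every $g$. Finally, $\dist(\hat x_i,x_i^*)\le q^4\,\dist(U_i,U_i^*)=O(\rho)$.
\end{proof}

\subsection{Tableaux}

The next definition isolates systems whose public data is cheap to encode.

\begin{definition}[Tableau system]
Let $G=G_\ell$, and let $W=|G_k|\ge9\ell$ for some $k$. A \emph{tableau} assigns a symbol $T(g,i,j)$, from an alphabet of constant size, to every \emph{cell} $(g,i,j)\in G\times[W]\times[W]$. A \emph{tableau system} specifies one predicate for each $(i,j)\in[W]^2$. For every $g\in G$, the predicate is applied to
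\begin{itemize}
\item the symbols $T(sg,i',j')$ with $s\in S_\ell$ and $(i',j')\in\{i,i+1\}\times\{j,j+1\}$, omitting those outside the grid, and
\item the $j$-th digit of $g$, taken to be $0$ if $j>9\ell$.
\end{itemize}
The tableau is a \emph{solution} if all predicates hold for all $g$.
\end{definition}

\begin{lemma}\label{lem:tableau}
Every tableau system has a constant-query verifier, for proofs of length $O(|G|W^2)$ that contain a designated tableau, with properties 1 and 2 of Lemma~\ref{lem:system}. It uses one uniform sample from a set of size $O(|G|W^2)$. Given the $W^2$ predicates, it runs in time $\poly(W)$.
\end{lemma}

\begin{proof}
Let $H=G_k$ and $\Gamma=G\times H\times H$, viewed inside the product $\calA$ of the three matrix algebras. By Lemma~\ref{lem:group}, taking five elements $N_i$ in each factor puts $\Gamma$ in the setting of Section~\ref{sec:codes}.

The cube of a connected graph has a Hamiltonian path, which can be found in polynomial time from a spanning tree \cite{Sek60}. So we can order $H$ as $h_1,\dots,h_W$ such that each $h_{i+1}h_i^{-1}$ lies in the list $S_k^3$ of products of three members of $S_k$. Identify the cell $(g,i,j)$ with $(g,h_i,h_j)$, and represent each symbol by $O(1)$ field elements. The cells examined by a predicate are then obtained by left multiplication by members of the constant-length list $S=S_\ell\times S_k^3\times S_k^3$.

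Only a constant number of different predicates is possible. The tableau system is therefore a system over $\Gamma$, with two kinds of public arrays. The first kind specifies, for each $(i,j)$, its predicate and the positions of $h_{i+1}h_i^{-1}$ and $h_{j+1}h_j^{-1}$ in $S_k^3$. The second kind is the single array $(g,h_i,h_j)\mapsto g_j$, where $g_j$ is the $j$-th digit of $g$. We need encodings of both that can be evaluated quickly.

An array of the first kind is a function on $H\times H$. By \eqref{eq:enc} it is the message of a word of $C_c(H\times H)$. Gaussian elimination finds such a word in time $\poly(W)$, and item 4 of Observation~\ref{obs:code} pulls it back to $C_c(\Gamma)$.

For the second kind, let $\chi_j\in C_c(\Gamma)$ be the word obtained in this way from the indicator of the $j$-th column of the grid. By item 3 of Observation~\ref{obs:code}, the digit $g_j$ is itself a word of $C_D(\Gamma)$. Hence
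\[
\sum_{j\le9\ell}\chi_j\cdot g_j
\]
lies in $C_{2c}(\Gamma)$, has the required message, and can be evaluated in time $\poly(W)$.

Group operations, evaluations of $\tau$, and conversions between group elements and proof addresses (using $\idx$) also take time $\poly(W)$. Now apply Lemma~\ref{lem:system}.
\end{proof}

\section{$\PCPP$s for machines}

\subsection{Word machines}

A \emph{grid system} of side $W$ places a constraint on each $2\times2$ window of a $W\times W$ array over a constant alphabet. The constraint may depend on the position of the window. We think of a symbol as having a constant number of \emph{tracks}.

\begin{definition}[Flat relation]
A relation on a constant number of strings of length $O(w)$ is \emph{flat} if, for some constant $K$ and every $W\ge Kw$, one can compute in time $\poly(W)$ a grid system of side $W$ with the following property. When the strings are written on separate tracks of the first row, the array can be completed to a solution if and only if they satisfy the relation. The relation may depend on the parameters given to the verifier.
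\end{definition}

\begin{observation}\label{obs:flat}
Flat relations are closed under conjunction, disjunction and existential quantification. A relation decided by a circuit of size $O(w)$, constructible in time $\poly(w)$, is flat.
\end{observation}

\begin{proof}
For the closure properties use separate tracks. For a disjunction add a selector that is constant over the array. For a circuit, keep the value of each input and of each gate constant along one column, on a suitable track. Give each gate its own row, with two tracks that are constant along that row. Equate these tracks with the two operands in their columns, and check the gate in its own column.
\end{proof}

In particular, addition, comparison and bitwise operations are flat.

\begin{definition}[Word machine]
Let $w=\Theta(\log m)$ be a power of two, and let $n\le mw$. A \emph{word} is a string of length $w$ over a fixed alphabet containing $0$ and $1$. A \emph{word machine} has a constant number of word registers, a memory of $m$ words, and a flat relation $\mathrm{Step}(R,a,v,v',R')$. In one step, starting with register contents $R$, it chooses an address $a$ that holds some word $v$, replaces $v$ by $v'$, and moves to register contents $R'$, subject to this relation.

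The initial register contents are computable in time $\poly(w)$, and the set of accepting register contents is flat. The memory initially holds the input $x\in\zo^n$ followed by zeros. Every run halts within $m$ steps, and $x$ is \emph{accepted} if some run ends with accepting register contents.
\end{definition}

\begin{theorem}[restatement of Theorem~\ref{thm:wordintro}]\label{thm:word}
The set $\calP\subseteq\zo^n$ accepted by a word machine has a fast $\PCPP$ of length $O(mw^2)$.
\end{theorem}

\begin{proof}
\emph{Normalization.} Precede the program by a loop of $O(m)$ steps that checks that the first $n$ symbols of memory are bits, and resets all other symbols of the $m$ words to zero. Let the machine idle after accepting. Its behavior now depends only on the first $n$ symbols of the initial memory.

Let $\hat n$ be the least power of two that is at least $n$, and let $n'=\max(1,\hat n/w)\le2m$. Take the least $\ell$ for which $q^{8(\ell-1)}$ is at least $n'$ and at least the new running time. Put $G=G_\ell$ and $N=|G|$. Then $N=\Theta(m)$, $\ell=O(w)$, and $n'$ divides $N$. We regard the machine as running for exactly $N$ steps on a memory of $N$ words. Take the least $W=|G_k|$ that exceeds a sufficiently large constant multiple of $w$, so that $W=\Theta(w)$.

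\emph{Local data.} The vertex $g\in G$ with $\idx(g)=i$ is responsible for step $i$ and for address $i$. It holds the following strings of length $O(w)$:
\begin{itemize}
\item a step $(R_i,a_i,v_i,v_i',R_i')$, a time stamp $\sigma_i$, and register contents $R_i''$;
\item the initial content $y_i$ of address $i$, its final content $y_i'$, and a time stamp $\sigma_i'$.
\end{itemize}
We require that $\mathrm{Step}(R_i,a_i,v_i,v_i',R_i')$ holds and that $0\le\sigma_i\le i$. For $i<N-1$ we require $R_i''=R_i'$. For $i=N-1$ we require that $R_i'$ is accepting and that $R_i''$ is the initial register contents. If $\hat n<w$, we also require that $y_i$ has period $\hat n$.

The vertex forms four \emph{sources} and four \emph{targets}:
\[
\begin{array}{lllll}
\text{sources:}&(1,i,R_i)&(2,i,y_i,0)&(2,a_i,v_i',i+1)&(3,i,y_i)\\[2pt]
\text{targets:}&(1,\,i+1\bmod N,\,R_i'')&(2,i,y_i',\sigma_i')&(2,a_i,v_i,\sigma_i)&(3,\,i+n'\bmod N,\,y_i).
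\end{array}
\]
By Lemma~\ref{lem:group} and Observation~\ref{obs:flat}, all of this is one flat relation on the digits of $g$, the local data and the eight records. The same relation serves every $g$. The only global requirement is
\begin{equation}\label{eq:multiset}
\text{the multiset of all sources equals the multiset of all targets.}
\end{equation}

\emph{Correctness of the requirements.} Suppose that they all hold. The records of type 1 show that $R_0$ is the initial register contents and that $R_{i+1}=R_i'$ for $i<N-1$. The records of type 3, together with the local condition on $y_i$, show that the string $y_0y_1\cdots y_{N-1}$ has period $\hat n$.

For type 2, fix an address $a$, accessed at the steps $i_1<i_2<\cdots$. The sources with this address have the distinct stamps $0,i_1+1,i_2+1,\dots$. Since $\sigma_{i_1}\le i_1$, the target of step $i_1$ must equal the source with stamp $0$. Inductively, the target of step $i_j$ must equal the source with stamp $i_{j-1}+1$, since the earlier sources are already matched and the later ones have stamps above $i_j$. So every step reads the word most recently stored at its address.

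The data therefore describes an accepting run. Its input $x^*$, which consists of the first $n$ symbols of $y_0y_1\cdots$, lies in $\calP$. Conversely, let $x\in\calP$. Fill the memory with repetitions of $x0^{\hat n-n}$ and take an accepting run. Give initial contents the stamp $0$, and give the word written in step $i$ the stamp $i+1$. Let $\sigma_i$ be the stamp of the word read in step $i$, and let $\sigma_i'$ be the final stamp at address $i$. Then all requirements hold.

\emph{The tableau system.} One group of tracks holds the grid system of the flat relation, with the digits of $g$ placed in the first row. The word $y_i$ and the four targets are copied down their columns to all rows.

A second group of tracks enforces \eqref{eq:multiset}. Every vertex has a constant number of \emph{slots}. Each slot is a track, and in each row it is either empty or holds a record. Each row also carries control data of constant size, which is required to be constant along the row. It states which slots are empty. For each nonempty slot it names a \emph{predecessor} slot in the previous row and a \emph{successor} slot in the next row, each at a vertex $sg$ with $s\in S_\ell$. We impose three conditions.
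\begin{itemize}
\item In the first row exactly four fixed slots are nonempty, and they hold the sources.
\item In the last row these four slots are nonempty, and they hold the targets.
\item The predecessor of a nonempty slot outside the first row is nonempty, names that slot as its successor, and agrees with it in every column.
\end{itemize}
These are predicates of the form allowed in a tableau system, and they are computable in time $\poly(w)$.

In a solution, following predecessors maps the targets injectively to equal sources. There are $4N$ of each, so \eqref{eq:multiset} holds. Conversely, if \eqref{eq:multiset} holds, match the sources with equal targets. Lemma~\ref{lem:route} delivers them in fewer than $W$ steps using a constant number of slots, and this schedule fills the tracks.

\emph{The verifier.} A cell $(g,i,j)$ with $j\le w$ holds the symbol in position $\idx(g)\,w+j-1$ of the initial memory, counting from $0$. Call it an \emph{input cell} if this position, reduced modulo $\hat n$, is less than $n$. Each of the $n$ input positions has the same number of input cells. Together they form at least a $w/(2W)=\Omega(1)$ fraction of all cells.

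Run the verifier of Lemma~\ref{lem:tableau}. Its sample includes a uniformly random cell. If that cell is an input cell, also check that the designated tableau agrees there with the corresponding bit of $x$. The proof has length $O(NW^2)=O(mw^2)$, and the bounds on queries, coins and time follow from Lemma~\ref{lem:tableau}. Completeness follows from the solution constructed above.

Suppose that the verifier rejects with probability $\rho$. If $\rho\ge\rho_0$ there is nothing to prove. Otherwise the designated tableau is $O(\rho)$-close to a solution, whose input cells hold some $x^*\in\calP$. The comparison with $x$ then fails with probability $\Omega(\dist(x,x^*))-O(\rho)$. This is at most $\rho$, and so $\dist(x,\calP)=O(\rho)$.
\end{proof}

\subsection{Turing machines and tilings}

\begin{proof}[Proof of Theorem~\ref{thm:TM}]
Let $w=\Theta(\log t)$ be a power of two. A word machine stores each tape of $M$ in blocks of $w$ cells, which takes $O(t/w)$ steps to set up. Its registers hold the state of $M$ and, for each head, the address of its block and a word that marks its position in the block. It then repeats the following $\lceil t/w\rceil$ times. For each tape, it loads the block containing the head and the two adjacent blocks. It runs $M$ for $w$ steps in a single instruction. Finally it stores the blocks and updates the addresses and markers.

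The instruction that runs $M$ is flat. Row $i$ holds the $3w$ loaded cells of each tape and the head markers before step $i$. A track that is constant along the row holds the state, the scanned symbols and the chosen transition. This track is checked against the marked cells, and it determines the next row locally. A halted machine idles. The result in row $w+1$ is copied up to the first row on separate tracks. All other instructions have circuits of size $O(w)$.

The word machine thus has $m=O(t/w)$, and Theorem~\ref{thm:word} gives length $O(tw)=O(t\log t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tiling}]
Let $w$ be the largest power of two that is at most $\log(ss')$. Cut the rectangle into $O(ss'/w^2)$ blocks of side at most $w$, having at most four different shapes. For each shape, the relation stating that four given boundary colorings extend to a tiling of the block is flat: write the tiling in the grid, and carry the boundary colors along rows and columns to the first row.

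A word machine visits the blocks row by row. It keeps the current horizontal boundary in memory and the current vertical boundary in a register. For each block it guesses the lower and right boundaries, and checks the block in one instruction. It also checks that the left, right and bottom sides of the rectangle are colored $0$. This takes $m=O(ss'/w^2)$ steps and words of memory, so Theorem~\ref{thm:word} gives length $O(ss')$.
\end{proof}

\begin{corollary}\label{cor:PCP}
Let $M$ be as in Theorem~\ref{thm:TM}. Given $x$ explicitly, and $t$ in binary, the claim that $M$ accepts $x$ has a constant-query $\PCP$ of length $O(t\log t)$, with perfect completeness and soundness error $1/2$, whose verifier runs in time $\poly(n,\log t)$.
\end{corollary}

\begin{proof}
Fix a binary code of constant rate and constant relative distance that a Turing machine encodes in time $O(n^K)$, for a constant $K$. If $t\ge n^K$, apply Theorem~\ref{thm:TM} to the set of encodings of accepted inputs, which is recognized in nondeterministic time $O(t)$. The verifier encodes $x$ itself. If $x$ is not accepted, then its encoding is $\Omega(1)$-far from this set.

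If $t<n^K$, the verifier can encode arbitrary public arrays by Gaussian elimination in time $\poly(n)$. Add to the system in the proof of Lemma~\ref{lem:tableau} two public arrays, which mark the input cells and hold the bits of $x$, and require agreement on every input cell. If $x$ is not accepted then the system has no solution, and Lemma~\ref{lem:system} gives rejection probability at least $\rho_0$. In both cases a constant number of repetitions suffices.
\end{proof}

\end{document}
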